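\documentclass{amsart}
\usepackage{amssymb,enumerate}
\usepackage{hyperref}

\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\codim}{codim}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\Fl}{{\mathcal F}}
\newcommand{\Ag}{{\mathcal A_g}}
\newcommand{\Mg}{{\mathcal M_g}}
\newcommand{\lie}{{\mathfrak g}}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[lem]{Definition}
\newtheorem{rmk}[lem]{Remark}

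\begin{document}

\title[Open Galois images from one prime]{Open Galois images from one prime of good reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Galois representations, Jacobians, hypersurfaces, Mumford--Tate conjecture, Zilber--Pink conjecture}
\subjclass[2020]{Primary 11F80, Secondary 11G10, 11G30, 14D07}

\begin{abstract}
We prove that good reduction at a single small prime forces the Galois representation of a curve of large genus to have open image, apart from exceptions that are either visible in Hodge theory or finite in number. Nothing is assumed about the reduced curve, or about the behaviour at other primes.

More precisely, consider curves of genus $g$, over number fields of bounded degree, that have potentially good reduction at a place of norm at most $g^{1/c}$, where $c$ is an absolute constant, and whose Jacobian has no factor of dimension at most $3$. Outside finitely many points and finitely many proper special subvarieties of $\Ag$, all these curves have open adelic image in $\GSp_{2g}(\hat\Z)$. We prove an analogous theorem for hypersurfaces over $\Q$ of dimension at least $3$.
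\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The Galois action on the torsion of a $g$-dimensional Jacobian $J$ over a number field $K$ is expected to have open image in $\GSp_{2g}(\hat\Z)$, unless some power of $J$ carries an extra Hodge class. When the image is open, $\Gal(K(J[\ell])/K)\cong\GSp_{2g}(\F_\ell)$ for all large $\ell$.

There are two standard ways of proving this for many curves at once. One is to prescribe the reduction at suitable primes, as in the work of Hall \cite{Hall} and of Anni and Dokchitser \cite{AD}, who obtain hyperelliptic curves with maximal image for every $\ell$. The other is to use Hilbert's irreducibility theorem or a sieve \cite{LSTX}, \cite{Zyw}. Both leave out a Zariski dense set of curves.

In a one-parameter family with large monodromy, Cadoret and Tamagawa \cite{CT} proved that only finitely many fibres of bounded degree have non-open image. Over a base of higher dimension, such as the moduli space $\Mg$, controlling these fibres involves two open problems. The first is the Mumford--Tate conjecture, which says that a small Galois image is caused by Hodge classes (see \cite{Pink} for known cases). The second is the Zilber--Pink conjecture, which says that Hodge classes imposing too many conditions occur only on a finite union of subvarieties. The known geometric form of the latter \cite{BKU} concerns components of positive dimension and says nothing about isolated points; see also \cite{BBU} for recent work on algebraic points.

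In this article we deal with both problems, up to finitely many exceptions, for curves with one small prime of potentially good reduction. Write $\Ag$ for the moduli space of principally polarised abelian varieties of dimension $g$.

\begin{thm}\label{main}
There is an absolute constant $c$ with the following property. For all $g\geq2$ and $\delta\geq1$ there is a finite union $Z\subset\Ag$ of points and proper special subvarieties, such that if $C$ is a curve of genus $g$ over a number field $K$, with Jacobian $J$, and
\begin{enumerate}
\item $C$ has potentially good reduction at some place $v\mid p$ with $N(v)^c\leq g$ and $[K_v:\Q_p]\leq\delta$,
\item $J$ has no abelian subvariety of dimension $1$, $2$ or $3$ defined over $K$, and
\item the point $[J]$ does not lie in $Z$,
\end{enumerate}
then the image of $\Gal(\overline K/K)$ in $\GSp_{2g}(\hat\Z)$ is open.
\end{thm}

The degree of $K$ is not bounded here, only one local degree. Hypothesis (2) is the one suggested by dimension counting. Having a factor of dimension $b$ imposes $b(g-b)$ conditions, which for large $g$ and $b\leq g/2$ is at most $\dim\Mg$ exactly when $b\leq3$. For these $b$ the corresponding curves are dense in $\Mg(\CC)$ \cite{CP}.

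An abelian variety has Mumford--Tate group $\GSp_{2g}$ if and only if it lies on no proper special subvariety, and by Deligne \cite{Del} this holds whenever the Galois image is open. The theorem therefore has the following consequences.

\begin{cor}\label{cor:main}
Fix $g$ and $\delta$, and consider the curves that satisfy $(1)$.
\begin{enumerate}[(i)]
\item Among those whose Jacobian has Mumford--Tate group $\GSp_{2g}$, the Mumford--Tate conjecture fails for at most finitely many $\overline\Q$-isomorphism classes.
\item Those whose Jacobian satisfies $(2)$ and has a smaller Mumford--Tate group lie on finitely many proper special subvarieties of $\Ag$. This applies in particular to geometrically simple Jacobians with endomorphism ring larger than $\Z$.
\end{enumerate}
\end{cor}

The method is not confined to abelian varieties.

\begin{thm}\label{hyper}
For every $n\geq3$ there is a constant $c_n$ with the following property. Let $p$ be a prime and $d\geq p^{c_n}$. Let $\Sigma$ be the set of hypersurfaces $X\subset\PP^{n+1}_\Q$ of degree $d$ with smooth reduction modulo $p$, for which the image of $\Gal(\overline\Q/\Q)$ is not open in the group of similitudes of $H^n_{\mathrm{prim}}(X_{\overline\Q},\Q_p)$. Then $\Sigma$ is not Zariski dense in the space of hypersurfaces.

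Moreover, $\Sigma$ is contained in a finite union of $\PGL_{n+2}$-orbits and of subvarieties along which the Mumford--Tate group is smaller than the generic one.
\end{thm}

Thus, among the hypersurfaces with smooth reduction at $p$, those outside a proper closed subset have no non-zero primitive Tate classes in $p$-adic cohomology over any number field. The $p$-adic Mumford--Tate conjecture holds for all the Hodge generic ones, with finitely many exceptions up to projective equivalence over $\overline\Q$.

These results fall short of what is conjectured. We cannot remove the local hypothesis (see Remark~\ref{limit}), the genus or degree has to be large, and we neither compute the exceptional sets nor bound the index of the image.

The proof uses the $p$-adic period maps of Lawrence and Venkatesh \cite{LV}, together with their idea of transferring the Ax--Schanuel theorem of Bakker and Tsimerman \cite{BT} to the $p$-adic setting. Cadoret and Stix \cite{CS} have used this circle of ideas to study fibres with virtually abelian Galois image. The argument in \cite{LV}, like the counting results of \cite{ELV}, concerns fibres with good reduction outside a fixed finite set. Only finitely many semisimple Galois representations then occur, and the auxiliary primes can be chosen to suit them. Here infinitely many representations occur and the prime is given in advance. What replaces that choice is that the Frobenius of \emph{every} curve of large genus over a small field has a small centraliser, so that all the subgroups it normalises can be handled together.

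\bigskip

The article is arranged as follows.

In Section~\ref{s:frob} we bound the multiplicities of Frobenius eigenvalues, and recall how a small Galois image constrains the Hodge filtration.

In Sections~\ref{s:irred} and~\ref{s:prim} we show that the filtrations constrained in this way form a subset of large codimension in the flag variety. The first of these sections treats subrepresentations, and the second treats imprimitive and other small groups. Both are pure linear algebra.

In Section~\ref{s:period} we turn a bound on this codimension into a statement about Zariski closures (Theorem~\ref{closure}).

In Section~\ref{s:open} we prove Theorems~\ref{main} and~\ref{hyper}, and in Section~\ref{s:ex} we spell out the result for hyperelliptic curves over $\Q$.

\subsection{Notation}$\;$\\

\noindent\underline{\bf Local setting}. We write:
\begin{itemize}
\item $F$ for a finite extension of $\Q_p$, with a fixed field embedding $F\subset\CC$;
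\item $\OO_F$ for its ring of integers and $\F_q$ for its residue field.
\end{itemize}

\noindent\underline{\bf Linear algebra}. For an integer $n\geq1$ we write:
\begin{itemize}
\item $D$ for a complex vector space of dimension $N$ with a non-degenerate form $\langle\,,\rangle$, alternating if $n$ is odd and symmetric if $n$ is even;
\item $G$ for its group of similitudes, $G_1$ for $\Sp(D)$ or $\SO(D)$, and $\lie$, $\lie_1$ for their Lie algebras;
\item $h^0,\dots,h^n$ for non-negative integers with $h^i=h^{n-i}$ and $\sum h^i=N$;
\item $\Fl$ for the variety of filtrations $D=\Fil^0\supseteq\dots\supseteq\Fil^{n+1}=0$ with $\dim\Fil^i/\Fil^{i+1}=h^i$ and $(\Fil^i)^\perp=\Fil^{n+1-i}$;
\item $A=\Fil^{\lfloor n/2\rfloor+1}$ and $a=\dim A$, so that $A\subseteq A^\perp=\Fil^{\lceil n/2\rceil}$.
\end{itemize}
We always assume that
\begin{equation}\label{H}
N\geq5,\qquad h^i\leq\tfrac35N\ \text{ for all }i,\qquad h^{n/2}>0\ \text{ if $n$ is even}.\tag{H}
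\end{equation}
Then $\lie_1$ is simple, $G_1$ acts transitively on $\Fl$, and $N/5\leq a\leq N/2$. A cocharacter \emph{defines} a filtration if $\Fil^i$ is the sum of its weight spaces of weight at least $i$. The constants implied by $O(N)$ are absolute.

\section{Frobenius action}\label{s:frob}

In this section a variety is either a smooth projective geometrically connected curve, in which case $n=1$, or a smooth hypersurface in $\PP^{n+1}$. Its cohomology means its primitive cohomology in degree $n$, and $N$ is the dimension of this space.

\subsection{Multiplicities of eigenvalues}

\begin{thm}\label{mult}Let $X_0$ be such a variety over $\F_q$ and let $L\geq1$ be an integer. Every eigenvalue of Frobenius on the cohomology of $X_0$ has multiplicity at most $2N/L+4q^{(n+1)L}$.
\end{thm}

For curves this is a form of the equidistribution of Frobenius angles in large genus, due to Tsfasman--Vl\u adu\c t \cite{TV} and Serre \cite{Ser}. We use the same positivity argument.

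\begin{lem}\label{fejer}
Let $\theta_1,\dots,\theta_N$ be real numbers and $M\geq0$. Suppose that $s_k=\sum_je^{ik\theta_j}$ is real and at most $M$ for $1\leq k<L$. Then no value occurs more than $2N/L+2M$ times among the $e^{i\theta_j}$.
\end{lem}

\begin{proof}
Put $c_k=1-k/L$ for $1\leq k<L$, so $\sum c_k\leq L/2$. The Fej\'er kernel $\kappa(\theta)=1+2\sum c_k\cos k\theta$ is non-negative, with $\kappa(0)=L$. Summing it over the $\theta_j$ gives $-2\sum c_ks_k\leq N$. As $|s_k|\leq2M-s_k$, we get $2\sum c_k|s_k|\leq2ML+N$. If $e^{i\theta}$ occurs $m$ times, then
\[
mL\leq\sum_j\kappa(\theta_j-\theta)\leq N+2\sum c_k|s_k|\leq2N+2ML.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mult}]
By the Weil conjectures the eigenvalues have the form $q^{n/2}e^{i\theta_j}$, and
\[
\#X_0(\F_{q^k})=\#\PP^n(\F_{q^k})+(-1)^nq^{nk/2}s_k.
\]
Use $\#X_0(\F_{q^k})\geq0$ if $n$ is odd, and $\#X_0(\F_{q^k})\leq\#\PP^{n+1}(\F_{q^k})$ if $n$ is even. In both cases $s_k\leq2q^{(n+1)k}$, and Lemma~\ref{fejer} applies.
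\end{proof}

\subsection{Galois images and de Rham cohomology}

Suppose that $X/F$ has a smooth model over $\OO_F$, and let $D_X$ be its de Rham cohomology. By Berthelot--Ogus \cite{BO}, this is the crystalline cohomology of the special fibre tensored with $F$. The $q$-power Frobenius therefore acts on $D_X$ as an $F$-linear similitude of the cup product. We write $\varphi_X$ for its \emph{semisimple part}. By Katz--Messing \cite{KM}, its eigenvalues are those of Theorem~\ref{mult}.

\begin{lem}\label{transfer}
Suppose that $X$ is defined over a number field $K\subset F$. Let $V$ be its \'etale cohomology with $\Q_p$-coefficients and $H$ the Zariski closure of the image of $\Gal(\overline K/K)$ in $\GL(V)$.
\begin{enumerate}[(i)]
\item There is an isomorphism $V\otimes_{\Q_p}\CC\cong D_X\otimes_F\CC$, preserving the forms up to a scalar, under which $\varphi_X\in H(\CC)$ and the Hodge filtration is defined by a cocharacter of $H_\CC$.
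\item If $H_\CC$ contains $G_1$, then the Galois image is open in the group of similitudes of $V$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) By the comparison theorem \cite{Tsu}, the restriction of $V$ to $\Gal(\overline F/F)$ is crystalline and $D_{\mathrm{dR}}(V)=D_X$, compatibly with the filtration, Frobenius and cup product. Hence all algebraic representations of $H$ give crystalline representations, and $D_{\mathrm{dR}}$ is a fibre functor on them. Frobenius is a tensor automorphism of this functor. The Hodge filtration is an exact tensor filtration, so it is defined by a cocharacter of the group of tensor automorphisms \cite[IV.2]{Saa}. Over $\CC$ the fibre functor is isomorphic to the forgetful one, which identifies that group with $H_\CC$. Finally, an algebraic group contains the semisimple parts of its elements.

(ii) The Lie algebra of the image has the same derived algebra as that of its Zariski closure, so it contains the Lie algebra of the isometry group. The multiplier is a non-zero power of the cyclotomic character, which has open image.
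\end{proof}

\section{Irreducibility}\label{s:irred}

In this section and the next, $\varphi\in G$ is a semisimple element whose eigenvalues on $D$ all have multiplicity at most $m$. The codimension of a subset of $\Fl$ means that of its Zariski closure.

\begin{dfn}
The \emph{weights} of a subspace $W\subseteq D$ with respect to a filtration are the integers $i$, taken with multiplicity $\dim(W\cap\Fil^i)/(W\cap\Fil^{i+1})$. We call $W$ \emph{balanced} if its mean weight is $n/2$. Let $R_w(\varphi)\subseteq\Fl$ be the set of filtrations that admit a $\varphi$-stable balanced subspace of dimension $w$.
\end{dfn}

\begin{prop}\label{reducible}
\begin{enumerate}[(i)]
\item If $1\leq w\leq a/2$, then
\[
\codim R_w(\varphi)\geq\Big\lceil\frac w{n+1}\Big\rceil\big(a-w-(n+1)m\big).
\]
\item If $a/2<w\leq N/2$ and $b=a/(4n)\geq1$, then
\[
\codim R_w(\varphi)\geq\tfrac12b(b-1)-mN.
\]
\end{enumerate}
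\end{prop}

\begin{lem}\label{degeneracy}
Fix a subspace $W\subseteq D$. The set of filtrations with $\dim(W\cap A^\perp)=e$ and $\dim(A\cap W^\perp)=k$ has codimension at least $ek-\frac12j(j+1)$, where $j=\min(e,k)$. In particular, its codimension is at least $\frac12j(j-1)$.
\end{lem}

\begin{proof}
The set is locally closed, and on it the pairing $W\times A\to\CC$ has constant rank. Take a smooth point of the set, and let $U=W\cap A^\perp$ and $U'=A\cap W^\perp$ be the two kernels there. The Lie algebra $\lie_1$ surjects onto the tangent space of $\Fl$. If $\xi\in\lie_1$ maps to a vector tangent to our set, then the derivative of the pairing along $\xi$ vanishes on the kernels, that is $\langle U,\xi U'\rangle=0$.

As $\xi$ varies, $\langle\,\cdot\,,\xi\,\cdot\,\rangle$ runs over all symmetric forms on $D$ if $n$ is odd, and over all alternating forms if $n$ is even. So the number of independent conditions on $\xi$ is the dimension of the image of $U\otimes U'$ in $\mathrm{Sym}^2D$ or $\bigwedge^2D$, respectively. The kernel of that map is $\bigwedge^2(U\cap U')$ or $\mathrm{Sym}^2(U\cap U')$, of dimension at most $\frac12j(j+1)$.
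\end{proof}

\begin{proof}[Proof of Proposition~\ref{reducible}]
The $\varphi$-stable subspaces of dimension $w$ form a finite union of products of Grassmannians of eigenspaces, of dimension at most $mw$. It therefore suffices to fix $W$, bound the codimension of the set of filtrations for which $W$ is balanced, and subtract $mw$.

Put $e=\dim(W\cap A^\perp)$, $e'=\dim(W\cap A)$ and $r=w-e$. The pairing between $W$ and $A$ has rank $r$, so $k=\dim(A\cap W^\perp)=a-r$. Exactly $r$ weights of $W$ are below $n/2$, each by at least $1/2$. Exactly $e'$ are above it, each by at most $n/2$. Hence, if $W$ is balanced,
\[
r\leq ne'\leq ne,\qquad\text{and so}\qquad e\geq\lceil w/(n+1)\rceil.
\]

(i) Here $k=a-w+e\geq e$, and Lemma~\ref{degeneracy} gives codimension at least $e(a-w+e)-\frac12e(e+1)\geq e(a-w)$. The claim follows, as $w\leq(n+1)\lceil w/(n+1)\rceil$.

(ii) If $e'<b$ then $r<a/4$, so both $e$ and $k$ exceed $b$, and we apply Lemma~\ref{degeneracy} to $W$. If $e'\geq b$ we apply it to $W^\perp$. The two dimensions are then $N-w-a+e'\geq e'$ and $e'$. In either case the codimension is at least $\frac12b(b-1)$.
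\end{proof}

\section{Primitivity and small subgroups}\label{s:prim}

\begin{dfn}
A connected reductive subgroup $H\subseteq G$ is \emph{small} if it does not contain $G_1$ and the irreducible constituents of the $H$-module $D$ all have the same dimension. Let $S(\varphi)\subseteq\Fl$ be the set of filtrations defined by a cocharacter of some small subgroup that is normalised by $\varphi$.
\end{dfn}

\begin{prop}\label{small}
We have $\codim S(\varphi)\geq N^2/40-mN-O(N)$.
\end{prop}

\subsection{Two dimension estimates}

\begin{lem}\label{involution}
We have $\dim\Fl\geq N^2/10-N$. If $s\in G$ is an involution whose two eigenspaces have dimension at least $N/3$, then its fixed locus in $\Fl$ has codimension at least $N^2/40-N$.
\end{lem}

\begin{proof}
At a given filtration, the tangent space $\lie_1/\Fil^0\lie_1$ has as its associated graded the part of negative degree of $\gr\lie_1\subset\End(\gr D)$. Choose a homogeneous basis of $\gr D$ that agrees with its dual basis up to order and signs. The adjoint involution then permutes the matrix units up to sign, fixing at most $N$ of them. So a set of $t$ matrix units that is stable under it spans a space meeting $\gr\lie_1$ in dimension at least $(t-N)/2$.

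The matrix units of negative degree correspond to unordered pairs of basis vectors of different degrees; call these pairs \emph{unequal}. By (H), their number is
\[
t_0=\tfrac12\Big(N^2-\sum_i(h^i)^2\Big)\geq N^2/5.
\]
This gives the first claim.

If the filtration is fixed by $s$, we may take the basis to consist of eigenvectors of $s$. The codimension of the fixed locus at this point is the dimension of the $(-1)$-eigenspace of $s$ on the tangent space. It is thus at least $(t_1-N)/2$, where $t_1$ is the number of unequal pairs with one member in each eigenspace. Suppose $\{x,y\}$ is an unequal pair inside one eigenspace and $z$ is a basis vector in the other. Then $\{x,z\}$ or $\{y,z\}$ is unequal, and each such pair arises from at most $N$ triples. Hence $(t_0-t_1)N/3\leq t_1N$, so $t_1\geq t_0/4\geq N^2/20$.
\end{proof}

\begin{lem}\label{irreducible}
A proper connected semisimple subgroup $H_1\subset G_1$ that acts irreducibly on $D$ has dimension at most $N^2/8+O(N)$.
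\end{lem}

\begin{proof}
If $H_1$ is not almost simple, then $D$ is a tensor product of two self-dual representations of dimensions $d_1,d_2\geq2$ with $d_1d_2=N$. In this case $\dim H_1\leq\sum\frac12d_i(d_i+1)\leq N^2/8+O(N)$.

If $H_1$ is almost simple, we may assume that it is classical of large rank $r$. The representation $D$ is not the standard one or its dual, since the invariant form on $D$ is unique up to scalars and $H_1\neq G_1$. All other non-trivial irreducible representations have dimension $\gg r^2$, so $\dim H_1=O(N)$.
\end{proof}

\subsection{Proof of Proposition~\ref{small}}

Let $H$ be small. We attach to it an object $B$, a subgroup or a subalgebra, and a closed subset $\Fl_B\subseteq\Fl$, compatibly with conjugation. They will have the following properties: $B$ lies in one of finitely many $G$-conjugacy classes, $\Fl_B$ contains all filtrations defined by cocharacters of $H$, and $\codim\Fl_B\geq N^2/40-O(N)$.

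\underline{Case of $D$ irreducible}. Let $B$ be the derived group of $H$, so that $H\subseteq\mathbb G_mB$. A complex reductive group has finitely many conjugacy classes of connected semisimple subgroups. Let $\Fl_B$ consist of the filtrations defined by cocharacters of $\mathbb G_mB$. These cocharacters have weights in $[0,n]$, so they form finitely many conjugacy classes, and $\Fl_B$ is a finite union of flag varieties of $B$. By Lemma~\ref{irreducible}, $\dim\Fl_B\leq\frac12\dim B\leq N^2/16+O(N)$. Now use Lemma~\ref{involution} and $\frac1{10}-\frac1{16}>\frac1{40}$.

\underline{Case of $D$ reducible}. Let $B\subset\End(D)$ be the algebra generated by $H$. It is semisimple and stable under taking adjoints. Up to conjugacy, such an algebra is determined by the dimensions, multiplicities and duality types of the simple modules occurring in $D$, so there are finitely many classes. Let $\Fl_B$ consist of the filtrations stable under the commutant of $B$. By Lemma~\ref{involution} it is enough to find an involution $s\in G$ that commutes with $B$ and has both eigenspaces of dimension at least $N/3$.

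Write $D$ as an orthogonal sum of submodules, each either simple or a sum of two totally isotropic simple modules. If there is only one summand, let $s$ act as $1$ and $-1$ on its two halves; this is a similitude with multiplier $-1$. Otherwise every summand has dimension at most $2N/3$, because the simple modules all have the same dimension. The summands can then be collected into two groups, each of total dimension at least $N/3$. Let $s$ act as $1$ on one and as $-1$ on the other.

\smallskip

If $\varphi$ normalises $H$, then it normalises $B$. So $B$ is a fixed point of $\varphi$ on its conjugacy class, which is a homogeneous space of $G$. Since $\varphi$ is semisimple, the tangent space of the fixed locus is a quotient of $\lie^\varphi$, and
\[
\dim\lie^\varphi\leq\dim\End(D)^\varphi\leq mN.
\]
Hence $S(\varphi)$ is covered by the sets $\Fl_B$, as $B$ runs over finitely many varieties of dimension at most $mN$.\qed

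\section{Period maps}\label{s:period}

Let $T$ be a smooth quasi-projective $\OO_F$-scheme and $\mathcal X\to T$ a smooth family of curves or of hypersurfaces whose Hodge numbers satisfy (H). For $x\in T(\OO_F)$, write $D_x$, $\varphi_x$ and $\Fil_x$ for the cohomology, semisimple Frobenius and Hodge filtration of the fibre. Given $w_0\geq1$, let $E_x$ be the Zariski closure of
\[
S(\varphi_x)\ \cup\bigcup_{w_0\leq w\leq N/2}R_w(\varphi_x)
\]
in the flag variety of $D_x\otimes_F\CC$. It is stable under the automorphisms of $\CC$ over $F$, so it is defined over $F$.

We say that an irreducible subvariety of $T_\CC$ has \emph{full monodromy} if the Zariski closure of the monodromy group of its smooth locus contains $G_1$.

\begin{thm}\label{closure}
Suppose that $\codim E_x\geq\dim T_F$ for all $x\in T(\OO_F)$. Let $\Sigma\subseteq T(\OO_F)$ be any set of points with $\Fil_x\in E_x$. Then no positive-dimensional irreducible component of the Zariski closure of $\Sigma$ has full monodromy.
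\end{thm}

The proof follows \cite[\S9]{LV}, and rests on the following consequence of the Ax--Schanuel theorem.

\begin{thm}[{\cite[Theorem~1.1]{BT}; see \cite[Corollary~9.2]{LV}}]\label{AS}
Let $Y$ be a smooth connected complex variety of positive dimension, with a polarised integral variation of Hodge structure whose algebraic monodromy group contains $G_1$. Let $\Phi\colon\tilde Y\to\Fl$ be the period map on the universal cover. If $E\subset\Fl$ is Zariski closed and $\codim E\geq\dim Y$, then no irreducible component of $\Phi^{-1}(E)$ has Zariski dense image in $Y$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{closure}]
Suppose that a component $Y_0$ of positive dimension has full monodromy. Its $F$-points are dense, so it is defined over $F$ and geometrically irreducible. Take a projective resolution of singularities $Y\to Y_0$, and let $\Sigma'\subset Y(F)$ be the preimage of $\Sigma$. This set is Zariski dense, and it lies in the preimage of $T(\OO_F)$, which is compact. As $Y$ is irreducible, this compact set contains a point $y$ such that \emph{every $p$-adic neighbourhood of $y$ meets $\Sigma'$ in a Zariski dense set}.

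Choose local coordinates $t=(t_1,\dots,t_r)$ at $y$. Solving the Gauss--Manin connection gives a formal map $\Phi$ from $(Y,y)$ to the flag variety of $D_y$. Its power series have coefficients in $F$ and converge near $t=0$ both $p$-adically and over $\CC$. Over $\CC$ they give the complex period map. Compose local equations for $E_y$ with $\Phi$ to obtain finitely many series in $F[[t]]$, again convergent in both topologies, and let $I$ be the ideal they generate.

For points $x$ that are $p$-adically close to $y$, parallel transport $D_x\to D_y$ is the identification given by the crystalline cohomology of their common special fibre (\cite[\S2]{BO}, \cite[\S3]{LV}). It preserves the form and carries $\varphi_x$ to $\varphi_y$, and hence $E_x$ to $E_y$. So our series vanish at all points of $\Sigma'$ near $y$.

Let $R$ be the coordinate ring of an affine neighbourhood of $y$. The complex analytic germ cut out by the series has finitely many components. By Theorem~\ref{AS}, some non-zero $f\in R\otimes_F\CC$ vanishes on all of them. By the analytic Nullstellensatz, after replacing $f$ by a power we have $f\in I\,\CC[[t]]$.

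Write $f=\sum\lambda_if_i$, with $f_i\in R$ non-zero and $\lambda_i\in\CC$ linearly independent over $F$. Comparing coefficients modulo $(t)^j$ shows that $f_1\in I+(t)^j$ for every $j$, so $f_1\in I$. The ring $F[[t]]$ is faithfully flat over the local ring of $p$-adically convergent series, so $f_1$ is a combination of our series with convergent coefficients. Thus $f_1$ vanishes at all points of $\Sigma'$ near $y$, contradicting the choice of $y$.
\end{proof}

\begin{lem}\label{andre}
Let $Y\subseteq T_\CC$ be an irreducible subvariety that does not have full monodromy. Then either the period map is constant on $Y$, or no point of $Y$ has Mumford--Tate group containing $G_1$.
\end{lem}

\begin{proof}
Pass to a resolution of $Y$. If the Mumford--Tate group of some point contains $G_1$, then the generic Mumford--Tate group on $Y$ has derived group $G_1$. By Andr\'e \cite[Theorem~1]{And}, the connected algebraic monodromy group is normal in it, and is therefore trivial. The period map is then constant, by the theorem of the fixed part.
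\end{proof}

\section{Open Galois images}\label{s:open}

\subsection{Jacobians}

\begin{proof}[Proof of Theorem~\ref{main}]
\underline{Reduction to one family}. Fix a prime $\ell\geq3$ different from $p$. A curve with potentially good reduction at $v$ acquires good reduction over $K_v^{\mathrm{nr}}(J[\ell])$. Let $F$ be the subfield fixed by a lift of Frobenius. It is totally ramified over $K_v$, of degree at most $\#\GL_{2g}(\F_\ell)$. Good reduction descends along unramified extensions, so $C$ has good reduction over $F$. Only finitely many fields $F$ arise. We may therefore fix $F$, with $q^c\leq g$, and consider curves over number fields $K\subset F$ with good reduction over $F$.

There are finitely many possibilities for the reduced curve $C_0/\F_q$, so we fix that too. Choose a scheme $T$ \'etale over the stack $\Mg$ over $\OO_F$, with an $\F_q$-point mapping to $C_0$. For example, take a slice of the Hilbert scheme of tricanonical curves, transversal to the orbit of $C_0$. By Hensel's lemma, every lift of $C_0$ to $\OO_F$ is the fibre at a point of $T(\OO_F)$. We have $\dim T_F=3g-3$, and $T_F\to\Ag$ has finite fibres by Torelli's theorem.

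Let $\Sigma\subseteq T(\OO_F)$ be the set of points that come from curves satisfying (2) whose $p$-adic Galois image is not open. We apply Theorem~\ref{closure} with $n=1$, $N=2g$, $a=g$ and $w_0=8$.

\smallskip
\underline{The codimension}. By Theorem~\ref{mult} with $L=800$, the eigenvalues of every $\varphi_x$ have multiplicity at most $g/200+4q^{1600}$. If $c$ is large enough, we can thus take $m=g/100$. Propositions~\ref{small} and~\ref{reducible} give
\begin{align*}
\codim S(\varphi_x)&\geq g^2/10-g^2/50-O(g),\\
\codim R_w(\varphi_x)&\geq g^2/32-g^2/50-O(g)&&\text{for }g/2<w\leq g,\\
\codim R_w(\varphi_x)&\geq\tfrac w2\big(\tfrac{49}{50}g-w\big)&&\text{for }8\leq w\leq g/2.
\end{align*}
The last bound is concave in $w$, so it is smallest at an endpoint. All three exceed $3g$ once $g$ is larger than an absolute constant, which we ensure by increasing $c$.

\smallskip
\underline{The filtration}. Let $x\in\Sigma$ come from $C/K$. We claim that $\Fil_x\in E_x$.

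If $J$ is not simple over $K$, then by (2) and Poincar\'e's reducibility theorem it has an isogeny factor of dimension $b$ with $4\leq b\leq g/2$. The de Rham cohomology of this factor is a $\varphi_x$-stable balanced subspace of $D_x$, so $\Fil_x\in R_{2b}(\varphi_x)$.

Suppose that $J$ is simple over $K$, and let $H$ be as in Lemma~\ref{transfer}. By Faltings \cite{Fal}, $H^\circ$ is reductive, with commutant given by $\End(J_{\overline K})\otimes\Q_p$. Over $\overline K$, the Jacobian is isogenous to a product of Galois conjugates of one simple abelian variety $J_0$. Say $\End(J_0)\otimes\Q$ has dimension $u^2$ over its centre, and the centre has degree $e$. Then every irreducible constituent of $H^\circ_\CC$ has dimension $2\dim J_0/(eu)$. By Lemma~\ref{transfer}(ii) the group $H^\circ_\CC$ is small, and by Lemma~\ref{transfer}(i) we have $\Fil_x\in S(\varphi_x)$.

\smallskip
\underline{Conclusion}. The period map is non-constant on every positive-dimensional subvariety of $T_\CC$. By Theorem~\ref{closure} and Lemma~\ref{andre}, each irreducible component of the closure of $\Sigma$ is therefore a point, or maps into a proper special subvariety of $\Ag$. Let $Z$ be the union, over all $F$ and $C_0$, of the resulting points and special subvarieties of $\Ag$ and of their Galois conjugates. This is a finite union, since they are all defined over $\overline\Q$.

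A curve that satisfies (1), (2) and (3) then has open image in $\GSp_{2g}(\Z_p)$. Cadoret \cite{Cad} has shown that if the $p$-adic Galois image of a fibre of an abelian scheme is open in the generic image, then so is the adelic one. Applied to the universal family with level $3$ structure, this shows that the image in $\GSp_{2g}(\hat\Z)$ is open.
\end{proof}

\subsection{Hypersurfaces}

\begin{proof}[Proof of Theorem~\ref{hyper}]
Take $F=\Q_p$ and $w_0=1$, and let $T$ be the space of smooth hypersurfaces of degree $d$ over $\Z_p$.

\smallskip
\underline{The codimension}. By Griffiths \cite{Gri}, $h^i$ is the number of $(n+2)$-tuples of integers in $[1,d-1]$ with sum $(i+1)d$. So as $d\to\infty$ we have $N\sim d^{n+1}$, and $h^i/N$ tends to the probability that a sum of $n+1$ independent uniform variables on $[0,1]$ lies in $[i,i+1]$. For four variables, an interval of length $1$ has probability at most $115/192<3/5$, and adding more variables cannot increase this maximum. Hence (H) holds for large $d$. Moreover, $\dim T_F\sim d^{n+1}/(n+1)!$, so $\dim T_F\leq N/20$ for large $d$.

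Let $\varepsilon>0$ be small in terms of $n$. By Theorem~\ref{mult} we can take $m=\varepsilon N$, provided that $d\geq p^{c_n}$ with $c_n$ large. Proposition~\ref{reducible}(i) then gives codimension at least
\[
a/2-(n+1)m\geq N/10-(n+1)\varepsilon N\geq N/20,
\]
while Propositions~\ref{reducible}(ii) and~\ref{small} give codimension $\gg_nN^2$. So the hypothesis of Theorem~\ref{closure} holds.

\smallskip
\underline{The filtration}. Let $x\in\Sigma$, with $V$ and $H$ as in Lemma~\ref{transfer}. If $V$ is absolutely irreducible, then by Clifford's theorem $H^\circ_\CC$ is reductive and its constituents all have the same dimension. Lemma~\ref{transfer} shows that $\Fil_x\in S(\varphi_x)$.

Otherwise there is a proper non-zero subrepresentation $W$, with coefficients in a finite extension of $\Q_p$. Replacing it by $W^\perp$ if necessary, we may assume that $w=\dim W\leq N/2$. The corresponding subspace of $D_x\otimes\CC$ is $\varphi_x$-stable; let $k$ be the sum of its weights. We argue as in \cite[\S2]{LV}. The character $\det W$ of $\Gal(\overline\Q/\Q)$ is crystalline at $p$, so it is the $(-k)$-th power of the cyclotomic character times a character of finite order. It is pure of weight $nw$, so $k=nw/2$. The subspace is therefore balanced, and $\Fil_x\in R_w(\varphi_x)$.

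\smallskip
\underline{Conclusion}. The space $T_\CC$ has full monodromy \cite{Bea}, so $\Sigma$ is not dense, by Theorem~\ref{closure}. By the infinitesimal Torelli theorem \cite[Theorem~9.8]{Gri}, an irreducible subvariety with constant period map lies in a single $\PGL_{n+2}$-orbit. The last assertion now follows from Lemma~\ref{andre}.
\end{proof}

\begin{rmk}\label{limit}
The argument needs the curve, and not just its Jacobian, to have potentially good reduction. If $C$ reduces to a chain of $g$ copies of one ordinary elliptic curve, then the centraliser of Frobenius contains $\GL_g$, which has an open orbit on $\Fl$. Our method gives no information about such curves.
\end{rmk}

\section{Hyperelliptic curves over $\Q$}\label{s:ex}

We finish by returning to the curves studied in \cite{AD}. Let $c$ be the constant of Theorem~\ref{main}, and let $P$ be the product of the odd primes up to $g^{1/c}$.

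\begin{cor}
For every $g\geq2$ there is a non-zero polynomial $\Psi\in\Z[a_0,\dots,a_{2g+1}]$ with the following property. Let
\[
f(x)=x^{2g+2}+a_{2g+1}x^{2g+1}+\dots+a_0\in\Z[x]
\]
have discriminant not divisible by $P$, and let $J$ be the Jacobian of $y^2=f(x)$. If $\Psi(a_0,\dots,a_{2g+1})\neq0$ and $J$ has no abelian subvariety of dimension $1$, $2$ or $3$ over $\Q$, then the adelic Galois image of $J$ is open. In particular,
\[
\Gal(\Q(J[\ell])/\Q)\cong\GSp_{2g}(\F_\ell)\quad\text{for all but finitely many primes }\ell.
\]
\end{cor}

\begin{proof}
The curve has good reduction at some prime dividing $P$, so hypothesis (1) of Theorem~\ref{main} holds with $\delta=1$. The hyperelliptic family has Zariski dense monodromy in $\Sp_{2g}$ \cite{AC}, so its image in $\Ag$ is not contained in $Z$. Take for $\Psi$ any non-zero polynomial that vanishes on the preimage of $Z$.
\end{proof}

\end{document}
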